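\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\mathrm e}
\renewcommand{\i}{\mathrm i}
\renewcommand{\d}{\mathrm d}
\newcommand{\kB}{\mathcal B}
\newcommand{\kC}{\mathcal C}
\newcommand{\kO}{\mathcal O}
\newcommand{\kQ}{\mathcal Q}
\newcommand{\kU}{\mathcal U}
\newcommand{\kV}{\mathcal V}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Exponential lifetime of typical symplectic slow manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

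\begin{abstract}
We study analytic slow-fast Hamiltonian systems with one fast degree of freedom and a normally elliptic slow manifold whose slow flow has a transverse homoclinic orbit. We prove that for almost every such Hamiltonian, and for every sufficiently small time-scale ratio $\epsilon$, some orbit starts on the slow manifold and reaches a distance of order one from it within time $\e^{C/\epsilon}$. This matches the known stability time $\e^{c/\epsilon}$ up to the constant in the exponent. In particular, no invariant slow manifold exists for any small $\epsilon$, and Arnold diffusion destroys the adiabatic invariant. The Hamiltonian does not depend on $\epsilon$ and no twist condition is imposed. The method does not require the computation of any exponentially small splitting.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many conservative models combine a slow motion with a fast oscillation. Balanced flow and gravity waves in the atmosphere, the drift and gyration of a charged particle, and mechanical systems with a stiff spring are of this kind \cite{BH,LK,Mac}. One would like to discard the oscillation by restricting the system to a \emph{slow manifold}. Whether such a manifold can be exactly invariant is an old question \cite{LK,Van}. If it cannot, one wants to know how long orbits stay near it.

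In this paper we answer both questions for typical analytic Hamiltonians with one fast degree of freedom and chaotic slow dynamics. There is no invariant slow manifold for any small $\epsilon$, and the shortest escape time lies between $\e^{C_1/\epsilon}$ and $\e^{C_2/\epsilon}$. The lower bound is known. The upper bound is our main result.

\subsection{Slow-fast Hamiltonian systems}
Let $J$ denote the standard symplectic matrix in any dimension, and consider
\begin{equation}\label{e.sys}
\dot w=\epsilon J\nabla_wH(w,z),\qquad \dot z=J\nabla_zH(w,z),
\end{equation}
with slow variables $w=(u,v)\in\R^{2d}$ and fast variables $z=(x,y)\in\R^2$. A family of nondegenerate minima of $H(w,\cdot)$ is a normally elliptic manifold of equilibria at $\epsilon=0$.

For analytic $H$, Gelfreich and Lerman \cite{GL1} used Neishtadt's averaging method \cite{Nei} to deform this manifold into one that is invariant up to an error $\kO(\e^{-c/\epsilon})$. The action of the fast oscillation is conserved to the same accuracy, so leaving the manifold takes an exponentially long time. Kristiansen and Wulff \cite{KW}, following a proposal of MacKay \cite{Mac}, constructed exponentially accurate symplectic slow manifolds for any number of fast degrees of freedom.

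\subsection{Sharpness of the exponential estimates}
Elliptic slow manifolds are not expected to persist in typical systems \cite{KW,Mac}. An example of Neishtadt, reproduced in \cite{GL1,KW}, shows that the exponentially small error cannot always be removed. It is a forced linear oscillator, and its orbits escape when $\epsilon$ belongs to a resonant sequence.

In a nonlinear system a nonzero error need not lead to escape. If $d=1$ and the slow motion is periodic, then under a nondegeneracy condition invariant tori confine the action for all time \cite{Arn,GL2}. For $d\ge2$ the tori no longer separate the energy levels. Escape is then a form of Arnold diffusion, driven by terms that are smaller than every power of $\epsilon$.

\subsection{Diffusion in analytic systems}
The closest earlier result is that of Gelfreich and Turaev \cite{GT}, which builds on work of Moeckel \cite{Moe} and Le Calvez \cite{LeC}. For a normally hyperbolic cylinder with twist and a transverse homoclinic cylinder, they proved that drift is generic in the analytic category. Clarke and Turaev \cite{CT} applied this mechanism to billiards. These results concern one system at a time, which for \eqref{e.sys} means a fixed $\epsilon$, and they give no bound on the drift time.

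Analytic genericity is also known for a priori unstable systems, where the splitting is of first order in the perturbation \cite{CL}. When the splitting is exponentially small, drift in exponential time has been proved for specially constructed families \cite{Bes,Zha}. See also \cite{FPSS} on the density of unstable elliptic equilibria. We know of no earlier result in which an exponentially long stability time is shown to be attained by almost every analytic Hamiltonian in an open set, for all small values of the parameter.

\subsection{Leaving a slow manifold}
Homoclinic excursions of the slow flow act on the fast plane by finitely many area-preserving maps. These are finite-time versions of scattering maps \cite{DLS}. They are $\e^{-c/\epsilon}$-close to maps that preserve the action and commute with each other. A transversality argument shows that their commutators are typically at least $\e^{-C/\epsilon}$.

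The difficulty is that $C$ is much larger than $c$. The effect that we can detect is far smaller than the square of the terms that we cannot compute, so a Melnikov argument is not available.

We get around this by composing the maps at random. After a change of coordinates, the expected increment of the action is constant on circles, up to an arbitrarily high power of $\e^{-c/\epsilon}$. Preservation of area then forces this constant to be exponentially smaller than the individual increments, \emph{whatever their size is}. It follows that some composition increases the action. Normal forms for several maps close to rotations, and for random compositions of such maps, appear in \cite{Mos,DK,CK}. Our notion of ``almost every'' follows \cite{HSY,KH}.

The main result is Theorem \ref{t.main}, and Section \ref{s.proof} contains its proof. In Appendix \ref{a.nf} we derive the normal form of \cite{GL1,Nei} together with its dependence on $H$.

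\section{The lifetime of a typical slow manifold}

We fix notation in Section \ref{ss.not} and list the hypotheses in Section \ref{ss.set}. The theorem is stated in Section \ref{ss.main} and illustrated in Section \ref{ss.ex}.

\subsection{Some notation}\label{ss.not}
A real point $z=(x,y)$ is identified with $x+\i y$. We put $I=(x^2+y^2)/2$ and $\partial_\varphi=x\partial_y-y\partial_x$, and write $\langle F\rangle$ for the mean of $F$ over rotations of $z$.

Let $\kV\subset\R^{2d}$ be open and bounded, and let $\nu>0$. We denote by $\kB$ the Banach space of bounded analytic functions on the complex $\nu$-neighbourhood of $\kV\times\{0\}$ in $\C^{2d+2}$ that are real at real points. The space $\kB'$ is defined in the same way with $\nu/2$ in place of $\nu$.

Fix $\varrho$ so large that this neighbourhood lies in the polydisc of radius $\varrho/2$. Give the cube $\kQ=[-1,1]^{\N_0^{2d+2}}$ the product of the uniform probability measures. For $H_1\in\kB$, $\kappa>0$ and $\bc=(c_\mu)\in\kQ$ set
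\begin{equation}\label{e.brick}
H_\bc=H_1+\kappa\sum_{\mu\in\N_0^{2d+2}}c_\mu\,\varrho^{-|\mu|}(w,z)^\mu .
\end{equation}
Let $\kU\subset\kB$ be open. A property holds for \emph{almost every} $H\in\kU$ if, for every family \eqref{e.brick} contained in $\kU$, it holds for $H_\bc$ with probability one. Such a property holds in particular on a dense subset of $\kU$.

\subsection{Setting and assumptions}\label{ss.set}
We work near a Hamiltonian $H_*\in\kB$ with the following properties.
\begin{itemize}
\item[(H1)] $H_*(w,z)=h(w)+\frac12A(w)z\cdot z+\kO(|z|^3)$, and $A(w)$ is positive definite for all $w\in\overline\kV$.
\item[(H2)] The slow system $w'=J\nabla h(w)$ has a periodic orbit $\gamma_0\subset\kV$ that is hyperbolic within its energy level. Its stable and unstable manifolds meet transversally in that level along an orbit contained in $\kV$.
\end{itemize}
We normalise $h=0$ on $\gamma_0$. Hypothesis (H2) is an open condition on $h$ alone, and it implies $d\ge2$.

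\subsection{Main result}\label{ss.main}

\begin{theorem}\label{t.main}
Assume (H1) and (H2). There are a neighbourhood $\kU$ of $H_*$ in $\kB$ and positive constants $r_0<r_1$, $E_0$, $C_1$, $C_2$ with the following properties.
\begin{itemize}
\item[(a)] Let $H\in\kU$ and let $\epsilon$ be small. A solution of \eqref{e.sys} with $w(t)\in\kV$ needs a time of at least $\e^{C_1/\epsilon}$ to pass from $|z|\le r_0$ to $|z|=r_1$.
\item[(b)] For almost every $H\in\kU$ there is $\epsilon_0>0$ such that the following holds for every $\epsilon\in(0,\epsilon_0)$, every $E\in[-E_0,E_0]$ and every $\zeta:\kV\to\R^2$ with $\|\zeta\|_{C^1}\le r_0$. There is a solution of \eqref{e.sys} with energy $E$ and $w(t)\in\kV$ for $0\le t\le T$, such that
\[
z(0)=\zeta(w(0)),\qquad |z(T)|=r_1,\qquad T\le\e^{C_2/\epsilon}.
\]
\end{itemize}
\end{theorem}

Part (a) follows from \cite{GL1,Nei} and is included for comparison. In part (b) the function $\zeta$ may depend on $\epsilon$ in any way. The result therefore covers the slow manifolds of \cite{GL1,KW} and every improvement of them.

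Call a graph $z=\zeta(w)$ \emph{invariant} if solutions starting on it stay on it while $w\in\kV$. Define its \emph{lifetime} $T_\epsilon(\zeta)$ as the infimum of the times at which a solution starting on it reaches $|z|=r_1$ without $w$ having left $\kV$.

\begin{cor}
For almost every $H\in\kU$ and all small $\epsilon>0$, no graph with $\|\zeta\|_{C^1}\le r_0$ is invariant, and every such graph satisfies
\[
C_1\le\epsilon\log T_\epsilon(\zeta)\le C_2 .
\]
\end{cor}
\begin{proof}
The bounds are (a) and (b). The solution in (b) leaves the graph because $r_1>r_0$.
\end{proof}

\subsection{Examples}\label{ss.ex}

\subsubsection{A stiff spring}
Let $H_*=\frac12|v|^2+U(u)+\frac12y^2+\frac12\omega(u)^2x^2$, where $U$ and $\omega>0$ are analytic and $\frac12|v|^2+U(u)$ satisfies (H2). The theorem applies to almost every small analytic perturbation of $H_*$. The uncoupled case $\omega\equiv1$ is allowed.

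\subsubsection{Nonlinear Schr\"odinger equation}
One of the examples in \cite{KW} couples a slow system to a field $z(s)$ on the circle through the Hamiltonian
\[
h(w)+\frac12\int_0^{2\pi}\big(|\partial_sz|^2+|z|^2+U(w,z)\big)\,\d s .
\]
Constant fields form an invariant subspace. After a constant rescaling of $t$ and $\epsilon$, the dynamics on it is \eqref{e.sys} with $H=h+\pi|z|^2+\pi U$. Suppose that $h$ satisfies (H2). Then, for almost every small analytic $U$, part (b) applies to every $C^1$-small graph that is invariant under translations in $s$.

\section{Proof of main result}\label{s.proof}

After some preliminaries we reduce the flow to seven area-preserving maps of a disc (Sections \ref{ss.chains} and \ref{ss.tree}). Their rotation angles are typically Diophantine (Section \ref{ss.dio}), which allows us to normalise them (Section \ref{ss.it}). We bound their commutators from below in Section \ref{ss.comm} and turn these bounds into drift in Section \ref{ss.drift}. The proof is completed in Section \ref{ss.end}.

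\subsection{Preliminary lemmas}
Throughout, $n$ is a large integer and $L=n^2$. Estimates are asserted for large $n$, uniformly in the other parameters. The letters $B$ and $C$ denote constants independent of $n$, which may change from line to line.

For $\frac1{n+1}\le\epsilon\le\frac1n$ put $s=(n\epsilon)^{-1/2}\in[1,1+\frac1n]$ and
\[
H^{s,E}(w,z)=H(w,sz)-E .
\]
This is an element of $\kB'$ that depends smoothly on $(s,E)$. We rescale $z$ by $s$ and use the slow time $\tau=\epsilon t$. Then \eqref{e.sys} on the level $H=E$ becomes
\begin{equation}\label{e.slow}
w'=J\nabla_wH^{s,E},\qquad z'=nJ\nabla_zH^{s,E}
\end{equation}
on the level $H^{s,E}=0$. The symplectic form is $\Omega_n=\d u\wedge\d v+n^{-1}\d x\wedge\d y$. The following lemma is proved in Appendix \ref{a.nf}.

\begin{lemma}\label{l.nf}
There are $c_0\in(0,1)$ and a complex neighbourhood of $H_*$ in $\kB'$ such that the following holds for all $H$ in it. On a fixed complex neighbourhood of $\overline\kV\times\{0\}$ there is an embedding $\Psi$ that preserves $\Omega_n$ and satisfies
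\[
H\circ\Psi=\bar h(w,I)+\kO(\e^{-c_0n}).
\]
Moreover $\Psi=(w,\psi_w(z))+\kO(1/n)$ and $\bar h=h_H+\kO(1/n)$. Here $\psi_w$ is independent of $n$, preserves area, and satisfies $H(w,\psi_w(z))=h_H(w,I)$. For $H=H_*$ we have $\psi_w(0)=0$. All these maps are analytic in $(w,z,H)$, real for real arguments, and bounded uniformly in $n$.
\end{lemma}

Let $\sigma>0$ be small and put $D=\{|z|\le3\sigma\}\subset\R^2$. We shall decrease $\sigma$, $E_0$ and $\kU$ finitely many times. We consider Hamiltonians $\bar h(w,I)+R(w,z)$, where $R$ is smooth on $\kV\times D$ and vanishes for $|z|\ge2\sigma$.

A function is \emph{tame} if for each $r$ its $C^r$ norm is at most $n^B$, with $B=B(r)$. We write $\kO_*(\gamma)$ for $\gamma$ times a tame function. A function $F[R]$ is \emph{tame in $R$} if for each $r$ there are $r'$ and $B$ such that $R\mapsto F[R]$ is a $C^2$ map from the ball $\|R\|_{C^{r'}}<n^{-B}$ to $C^r$, bounded together with its first two derivatives by $n^B$.

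Since a loss of derivatives is allowed, the chain rule and the contraction principle show that tameness in $R$ is preserved by the following operations:
\begin{itemize}
\item sums, products and compositions;
\item flows, over bounded times, of vector fields that vanish at $R=0$;
\item solving at most $n^B$ scalar equations near a tame solution for $R=0$ at which the linearisation has an inverse of norm at most $n^B$.
\end{itemize}
We call $R$ \emph{admissible} if $R=\kO_*(\e^{-c_0n})$, and we put
\[
\delta=\e^{-c_0n/2}.
\]
If $F$ is tame in $R$ and $R$ is admissible, then for each fixed $r$
\begin{equation}\label{e.close}
F[R]-F[0]=\kO_*(\delta^2),\qquad\text{and hence}\qquad\|F[R]-F[0]\|_{C^r}\le\delta .
\end{equation}

We also need a quantitative transversality lemma. A \emph{box} in $\kQ$ is a product of intervals of length at least $\e^{-n}/2$, all but finitely many of which are $[-1,1]$.

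\begin{lemma}\label{l.sub}
For every $K>0$ there is $K'>0$, depending only on $K$, with the following property. Let $\kC(\bc,Y)\in\R^5$ be defined for $\bc$ in a box and $Y$ in a rectangle in $[-2,2]^3$. Suppose that $\kC$ and all $\partial_{c_\mu}\kC$ are $n^B$-Lipschitz in the supremum norm, and that $|\partial_{c_\mu}\kC|\le n^B2^{-|\mu|}$.

Call $(\bc,Y)$ \emph{$K$-regular} if for every unit vector $\omega\in\R^5$ there is $\mu$ with $|\omega\cdot\partial_{c_\mu}\kC(\bc,Y)|\ge\e^{-Kn}$. Then, for $\bc$ outside a subset of the box of relative measure at most $\e^{-3n}$, we have $|\kC(\bc,Y)|>\e^{-K'n}$ whenever $(\bc,Y)$ is $K$-regular.
\end{lemma}
\begin{proof}
Put $\Lambda=\e^{(5K+1)n}$ and $\eta=\Lambda^{-8}\e^{-5n}=:\e^{-K'n}$. At a $K$-regular point choose five indices $\mu$ in turn, each time taking $\omega$ orthogonal to the columns $\partial_{c_\mu}\kC$ already chosen. The resulting $5\times5$ Jacobian has determinant at least $\e^{-5Kn}$ in modulus, so its inverse has norm at most $\Lambda$. The indices satisfy $|\mu|=\kO(n)$, so there are at most $n^B$ possible choices.

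Suppose that also $|\kC|\le\eta$. Move $Y$ to the nearest point of an $\eta$-net with $\kO(\eta^{-3})$ points. There $|\kC|\le n^B\eta$, and the inverse Jacobian has norm at most $2\Lambda$.

Now fix the five indices, the net point and all other coordinates of $\bc$. Cut the remaining five-dimensional box into $\kO(\Lambda^{10})$ rectangles with sides at most $\Lambda^{-2}$. On a rectangle containing a point as above, $\kC$ multiplies distances by at least $1/(4\Lambda)$. So these points form a subset of the rectangle of diameter at most $n^B\Lambda\eta$.

The five-dimensional box has volume at least $2^{-5}\e^{-5n}$. By Fubini's theorem the exceptional set has relative measure at most $n^B\eta^{-3}\Lambda^{10}(\Lambda\eta)^5\e^{5n}\le\e^{-3n}$.
\end{proof}

\subsection{Chains}\label{ss.chains}
Near a point of $\gamma_0$ choose analytic coordinates $(\vartheta,e,\xi^s,\xi^u)$, centred at that point, such that $e=h$ and
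\[
\d u\wedge\d v=\d\vartheta\wedge\d e+\d\xi^s\wedge\d\xi^u .
\]
Let $\Pi$ be the Poincar\'e map of $\gamma_0$ on $\{\vartheta=e=0\}$. We take the $\xi^s$ and $\xi^u$ coordinate spaces to be its stable and unstable subspaces, and use the norm $\max(|\xi^s|,|\xi^u|)$.

We use the Birkhoff--Smale theorem in the cross form due to Shilnikov \cite{Shi}. By (H2) there are infinitely many transverse homoclinic orbits in $\kV$. Fix six of them, $\gamma_1,\dots,\gamma_6$. Let $\Pi_a$ be the transition map along $\gamma_a$, from a neighbourhood of a point on the local unstable manifold to a neighbourhood of a point on the local stable manifold.

Let $\Xi$ be a small product of closed balls about $0$, of diameter less than $1$, and let $N$ be large. Then the maps $T_0=\Pi^N$ and $T_a=\Pi^N\Pi_a\Pi^N$ have branches $\xi\mapsto\bar\xi$ given by
\[
(\bar\xi^s,\xi^u)=X_a(\xi^s,\bar\xi^u),\qquad(\xi^s,\bar\xi^u)\in\Xi,\qquad a=0,\dots,6 .
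\]
Here $X_a$ is analytic, maps $\Xi$ into its interior, and has a Lipschitz constant as small as we wish. The orbit $\gamma_a$ has itinerary $\dots00a00\dots$, and all orbit segments involved lie in a compact subset of $\kV$.

Now consider $\bar h+R$ on its zero level. Solving for $e$ gives coordinates $(\xi,z)$ on the section $\vartheta=0$, in which the symplectic form is
\begin{equation}\label{e.form}
\d\xi^s\wedge\d\xi^u+n^{-1}\d x\wedge\d y .
\end{equation}
For $R=0$ the action $I$ is conserved, $w$ follows the flow of $\bar h(\cdot,I)$, which is close to $h$, and $z'=-\i n\,\partial_I\bar h\,z$. The return maps are therefore
\begin{equation}\label{e.ret0}
(\bar\xi^s,\xi^u)=X_a(\xi^s,\bar\xi^u,I),\qquad z_+=\e^{\i n\Theta_a(\xi^s,\bar\xi^u,I)}z,
\end{equation}
where $\Theta_a=-\int\partial_I\bar h\,\d\tau$ along the segment. The maps $X_a$ and $\Theta_a$ are analytic and uniformly bounded on a fixed complex neighbourhood of $\Xi$, for complex $(H,I)$ near $(H_*,0)$. We arrange that $X_a$ maps this neighbourhood into itself with Lipschitz constant at most $1/5$.

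The flow of $\bar h$ over bounded times is tame. The flow of $\bar h+R$ is its composition with the flow of the pulled-back vector field of $R$, and is thus tame in $R$. The equations for $e$, for the return time and for $\xi^u$ are uniformly nondegenerate at $R=0$. Hence the return maps for $\bar h+R$ have the form
\begin{equation}\label{e.ret}
(\bar\xi^s,\xi^u)=X_a[R](\xi^s,\bar\xi^u,z),\qquad z_+=Z_a[R](\xi^s,\bar\xi^u,z),
\end{equation}
where $X_a$ and $Z_a$ are tame in $R$ and take values in $\Xi$ and $D$.

A \emph{chain} with word $a_0\dots a_{\ell-1}$ is a sequence $(\xi_j,z_j)\in\Xi\times D$, $0\le j\le\ell$, in which points $j$ and $j+1$ are related by \eqref{e.ret} with $a=a_j$. A chain lies on an orbit of $\bar h+R$.

\begin{lemma}\label{l.ref}
For each word of length $\ell\le4L+1$ and each $z\in D$ there is a chain with $\xi_0^s=0$, $z_0=z$ and $\xi^u_\ell=0$, which as a function of $z$ is tame in $R$. We call it the \emph{reference chain} from $z$.

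Each map $z\mapsto z_j$ is a diffeomorphism of $D$ whose inverse is tame in $R$. If $R=0$ or $|z|\ge2\sigma$, it is a rotation by an angle depending on $I$. The map $z\mapsto z_\ell$ preserves area.
\end{lemma}
\begin{proof}
For $R=0$ the action is constant. The contraction principle gives the $\xi_j$, and \eqref{e.ret0} then gives the $z_j$.

Linearise the equations at this solution and add forcing terms of size at most $1$. Since $z_j\cdot\i z_j=0$, the variation of $I(z_j)$ changes by $\kO(1)$ at each step, and so it is $\kO(\ell)$. By contraction the variations of the $\xi_j$ are $\kO(\ell)$. Those of the $z_j$ are then $\kO(n\ell^2)$. The inverse of the linearisation is thus bounded by $n^B$, and the chain persists and is tame in $R$.

The map $z\mapsto z_j$ is unchanged for $|z|\ge2\sigma$. Its composition with the inverse of its value at $R=0$ is $C^1$-close to the identity. It is therefore a diffeomorphism of $D$.

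Finally, the return maps preserve \eqref{e.form}. On the two-parameter family of reference chains, $\d\xi^s\wedge\d\xi^u$ vanishes at $j=0$ and at $j=\ell$. So $z\mapsto z_\ell$ preserves area.
\end{proof}

Let $G$ and $G_{\rm mid}$ be the maps $z\mapsto z_{2L}$ and $z\mapsto z_L$ for the word $0^{2L}$. Let $G_a$ be the map $z\mapsto z_{4L+1}$ for the word $0^{2L}a0^{2L}$. The maps
\[
g_a=G^{-1}\circ G_a,\qquad a=0,\dots,6,
\]
are area-preserving diffeomorphisms of $D$, tame in $R$. At $R=0$ they reduce to commuting maps
\[
S_a(z)=\e^{\i\alpha_a(I)}z .
\]
Here $\alpha_a/n$ is the sum of the $\Theta$'s along the reference chain of $0^{2L}a0^{2L}$, minus the corresponding sum for $0^{2L}$.

For $a=1,\dots,6$ choose a point $w_a\in\gamma_a$ and a small flow box $U_a$ around it. We require that the closure of $U_a$ meets $\gamma_a$ in one arc and misses the other six orbits $\gamma_{a'}$. By uniform contraction, the reference chain of $0^{2L}a0^{2L}$ at $R=0$ follows $\gamma_a$ as closely as we wish, once $\sigma$ and $H-H_*$ are small and $n$ is large. We may therefore assume:
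\begin{itemize}
\item[(U)] At $R=0$, the orbits defining $G_a$ cross $U_a$ in one arc, which passes close to $w_a$. The orbits defining $G$ and $G_{a'}$, $a'\ne a$, stay away from $U_a$.
\end{itemize}

\subsection{From maps to orbits}\label{ss.tree}
The next lemma shows that the maps $g_a$ describe true orbits with itineraries of any length.

\begin{lemma}\label{l.tree}
There is $\varkappa>0$ with the following property. Let $R$ be admissible, and let $\Delta=\{\xi^s=0,\ z=\hat\zeta(\xi^u)\}$, where $\hat\zeta$ is $\varkappa$-Lipschitz with values in $D$. For each word $\ba=a_1\dots a_t$, $t\ge0$, there is a chain that starts on $\Delta$ and has word
\[
0^{2L}a_10^{2L}\cdots a_t0^{2L}.
\]
Denote its length by $\ell$ and put $z(\ba)=G_{\rm mid}^{-1}(z_{\ell-L})$. Then
\begin{equation}\label{e.tree}
|z(\ba a)-g_a(z(\ba))|\le n^B2^{-L}\qquad\text{for all }\ba\text{ and }a .
\end{equation}
\end{lemma}
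\begin{proof}
The equations \eqref{e.ret}, together with $\xi^s_0=0$, $z_0=\hat\zeta(\xi_0^u)$ and $\xi^u_\ell=0$, form a fixed point problem for a continuous self-map of $(\Xi\times D)^{\ell+1}$. Brouwer's theorem gives the chain.

\emph{Comparison of chains.} For two chains with the same word of length $\ell$, let $d^s_j$ and $d^u_j$ be the distances between their $\xi^s_j$ and their $\xi^u_j$ coordinates. Put
\[
d^c_j=C_0\big(|I(z_j)-I(z_j')|+n^{-4}|z_j-z_j'|\big),\qquad \hat d_j=\max(d^s_j,d^u_{j+1}).
\]
For a large constant $C_0$, \eqref{e.ret0} and \eqref{e.close} give
\begin{align}
\max(d^s_{j+1},d^u_j)&\le\tfrac14\hat d_j+\tfrac18\min(d^c_j,d^c_{j+1}),\label{e.c1}\\
|d^c_{j+1}-d^c_j|&\le Cn^{-3}\big(\hat d_j+\min(d^c_j,d^c_{j+1})\big).\label{e.c2}
\end{align}
Indeed, one first obtains both inequalities with $d^c_j$ in place of the minimum, and with coefficients $\frac15+o(1)$ and $\frac1{10}$ in the first. The second then allows us to pass to the minimum.

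Suppose that $d^u_j\ge\max(d^s_j,d^c_j)$. Then \eqref{e.c1} gives $d_j^u\le\frac12d^u_{j+1}$, and \eqref{e.c1}--\eqref{e.c2} give $d^u_{j+1}\ge\max(d^s_{j+1},d^c_{j+1})$. By induction, and by the same argument in reverse time, we obtain:
\begin{itemize}
\item[(F)] if $d^u_j$ is the largest of the three distances at $j$, then all three are at most $2^{i-\ell}$ at every index $i\ge j$;
\item[(B)] if $d^s_j$ is the largest, then all three are at most $2^{-i}$ at every index $i\le j$.
\end{itemize}
In particular $\max(d^s_j,d^u_j)\le d^c_j+2^{-L}$ for $L\le j\le\ell-L$. Take $\ell=4L+1$ and insert this into \eqref{e.c2}. Since $Ln^{-3}\to0$, we find
\begin{equation}\label{e.c3}
d^c_{3L+1}\le2\,(d^c_L+2^{-L}).
\end{equation}

\emph{Proof of \eqref{e.tree}.} Write $\approx$ for equality up to $\kO(2^{-L})$ in the distance $d^c$. Let $(z_j)$, $0\le j\le4L+1$, be the fast coordinates in the last $4L+1$ steps of the chain of $\ba a$. These steps have word $0^{2L}a0^{2L}$. Let $(z_j')$ be the fast coordinates of the reference chain from $z(\ba)$ with this word.

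The chains of $\ba$ and $\ba a$ both start on $\Delta$. For small $\varkappa$, (F) therefore applies to their common part with $j=0$, and gives $z_L\approx G_{\rm mid}z(\ba)$.

Next compare the first $2L$ steps of the primed chain with the reference chain of $0^{2L}$ from $z(\ba)$. Here $d^s_0=d^c_0=0$, so (F) gives $z'_L\approx G_{\rm mid}z(\ba)$. By \eqref{e.c3}, $z_{3L+1}\approx z'_{3L+1}$.

Finally compare the last $2L$ steps of the primed chain with the reference chain of $0^{2L}$ from $g_az(\ba)$. Both end with $\xi^u=0$ and $z=G_az(\ba)$, so (B) gives $z'_{3L+1}\approx G_{\rm mid}g_az(\ba)$. Applying the tame map $G_{\rm mid}^{-1}$ yields \eqref{e.tree}.
\end{proof}

\subsection{The rotation angles}\label{ss.dio}
The angles $\alpha_a$ are determined by $n$ and by the Hamiltonian $H\in\kB'$ in Lemma \ref{l.nf}. We call $H$ \emph{Diophantine} at level $n$ if
\begin{equation}\label{e.dio}
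\max_{1\le a\le6}\dist\big(k(\alpha_a(I)-\alpha_0(I)),2\pi\Z\big)\ge(nk)^{-2}
\end{equation}
for all $k\ge1$ and all values of $I$ on $D$.

\begin{lemma}\label{l.dio}
Let $\kU$, $\sigma$ and $E_0$ be small, and let the family \eqref{e.brick} lie in $\kU$. For almost every $\bc$ and all large $n$, all the Hamiltonians $H_\bc^{s,E}$ with $1\le s\le1+\frac1n$ and $|E|\le E_0$ are Diophantine at level $n$.
\end{lemma}
\begin{proof}
Put $\beta_a=(\alpha_a-\alpha_0)/n$. This is the sum over $j$ of the differences of $\Theta$ along two reference chains whose words differ only at position $2L$. Since the $X_a$ are contractions, the $j$th term is $\kO(5^{-|j-2L|})$. This holds also for complex $(H,I)$ near $(H_*,0)$. So $\beta=(\beta_1,\dots,\beta_6)$ is analytic and bounded on a fixed neighbourhood of $(H_*,0)$. By Cauchy's estimate its first two derivatives are bounded uniformly in $n$.

Take $I=0$ and $H=H_*+p(w)x^2$ with a small polynomial $p$. Then $h_H=h+\omega_pI+\kO(I^2)$, where $\omega_p^2=\det A+2pA_{22}$. By dominated convergence $\beta_a\to-\Lambda_a(\omega_p)$ as $n\to\infty$, where
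\[
\Lambda_a(F)=\sum_{j\in\Z}\Big(\int_{\gamma_{a,j}}F\,\d\tau-\int_{\gamma_{0,j}}F\,\d\tau\Big)
\]
and $\gamma_{a,j}$ is the segment of $\gamma_a$ that belongs to the $j$th letter of its itinerary. By Vitali's theorem, the derivatives at $H_*$ in the direction $px^2$ converge to $-\Lambda_a(pA_{22}/\omega_0)$.

These six functionals of $p$ are continuous in the $C^1$ norm. They are linearly independent, as one sees by testing them on bump functions in the $U_a$. They are therefore independent on polynomials. Hence there are six monomials of the form $w^\mu x^2$ such that the Jacobian of $\beta$ at $(H_*,0)$ with respect to their coefficients converges to an invertible matrix.

For small $\kU$, $\sigma$ and $E_0$ this Jacobian stays close to that matrix. Thus $\beta(H^{s,E}_\bc,I)$ is a uniformly bi-Lipschitz function of the six corresponding coordinates of $\bc$.

It follows that, for fixed $(s,E,I)$ and $k$, the left side of \eqref{e.dio} is less than $\eta$ with probability $\kO(\eta^6)$. This left side is $\kO(nk)$-Lipschitz in $(s,E,I)$. Take $\eta=(nk)^{-2}$ and a net of mesh $\eta/(nk)$ in these three variables. The probability that \eqref{e.dio} fails for the given $k$ and some $(s,E,I)$ is then
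\[
\kO\big(\eta^6(nk/\eta)^3\big)=\kO\big((nk)^{-3}\big).
\]
This is summable in $k$ and $n$, and the Borel--Cantelli lemma applies.
\end{proof}

Put $\lambda_k(I)=\frac17\sum_{a=0}^6\e^{\i k\alpha_a(I)}$. Condition \eqref{e.dio} implies
\begin{equation}\label{e.gap}
1-|\lambda_k(I)|\ge C^{-1}(nk)^{-4}\quad(k\ne0),\qquad\max_b|\e^{\i\alpha_b(I)}-1|\ge n^{-3}.
\end{equation}

\subsection{Iterative lemma}\label{ss.it}
We now look for coordinates in which the mean increment of the action is almost constant on circles.

\begin{lemma}[The Iterative Lemma]\label{l.it}
Assume \eqref{e.dio} and fix $M\in\N$. There is an area-preserving diffeomorphism $\Phi$ of $D$, with $\Phi^{\pm1}$ tame in $R$ and $\Phi[0]=\mathrm{id}$, such that for admissible $R$ the maps $f_a=\Phi\circ g_a\circ\Phi^{-1}$ satisfy
\begin{equation}\label{e.mart}
\frac17\sum_{a=0}^6I\circ f_a-I=m+q,\qquad m=\langle m\rangle,\quad\|m\|_{C^2}\le\delta,\quad|q|\le\delta^M .
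\end{equation}
\end{lemma}
\begin{proof}
Let $PF=\frac17\sum_aF\circ g_a$ and $P_0F=\frac17\sum_aF\circ S_a$. Write $PI-I=m+q$ with $m=\langle PI-I\rangle$. Both terms are tame in $R$, and they vanish if $R=0$ or $|z|\ge2\sigma$.

Expand $q=\sum_{k\ne0}q_k$, where
\[
q_k(z)=\frac1{2\pi}\int_0^{2\pi}q(\e^{\i\varphi}z)\e^{-\i k\varphi}\,\d\varphi .
\]
These functions are smooth on all of $D$, and $\|q_k\|_{C^r}\le C|k|^{-j}\|q\|_{C^{r+j}}$ for all $j$. Define
\[
\chi=\sum_{k\neq0}\frac{q_k}{\i k(1-\lambda_k)},\qquad F=\partial_\varphi\chi .
\]
Then $F-P_0F=q$. By \eqref{e.gap}, for each $r$ there is $r'$ with $\|\chi\|_{C^r}\le n^B\|q\|_{C^{r'}}$.

Let $\phi$ be the time-one map of $J\nabla\chi$. It preserves area, it is tame in $R$, and it is the identity if $R=0$ or $|z|\ge2\sigma$. Replace $g_a$ by $\phi g_a\phi^{-1}$, and denote the new averaging operator by $P_+$.

Let $R$ be admissible and suppose that $q=\kO_*(\gamma)$ with $\gamma\le\delta^2$. Then $I\circ\phi=I+F+\kO_*(\gamma^2)$. Using \eqref{e.close} we get
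\[
(P_+I-I)\circ\phi=P(I\circ\phi)-I\circ\phi=m+(P-P_0)F+\kO_*(\gamma^2)=m+\kO_*(\delta^2\gamma).
\]
Since $m=\kO_*(\delta^2)$, we also have $m\circ\phi^{-1}=m+\kO_*(\delta^2\gamma)$. The new $q$ is therefore $\kO_*(\delta^2\gamma)$. Initially $\gamma=\delta^2$, and $M$ such steps prove the lemma.
\end{proof}

From now on the exponents $B$ may depend on $M$. It is essential that the exponential rates in the next section do not.

\subsection{Lower bounds for commutators}\label{ss.comm}
In order to differentiate with respect to the Hamiltonian, we freeze the normal form on small sets of parameters. Divide the ranges of $s$, of $E$, and of each $c_\mu$ with $|\mu|\le2n$ into equal intervals of length between $\e^{-n}/2$ and $\e^{-n}$. This divides the space of parameters $(\bc,s,E)$ into \emph{cells}. Each cell is the product of a box in $\kQ$ and one of $\kO(\e^{2n})$ rectangles. On a cell, $H_\bc^{s,E}$ varies by $\kO(\e^{-n})$ in $\kB'$.

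In each cell that contains a Diophantine Hamiltonian, select one. Let $\Psi$, $\bar h$ and $\alpha_a$ be those of the selected Hamiltonian. Let $\chi_0(z)$ be a radial cutoff, equal to $1$ for $|z|\le3\sigma/2$ and to $0$ for $|z|\ge2\sigma$. For all parameters in the cell put
\begin{equation}\label{e.R}
R=\chi_0\cdot(H_\bc^{s,E}\circ\Psi-\bar h).
\end{equation}
This $R$ is admissible. It is affine in $\bc$ and smooth in $(s,E)$, and $\|\partial_{c_\mu}R\|_{C^r}\le C2^{-|\mu|}$. Lemma \ref{l.it} now defines maps $f_a$ for all parameters in the cell. By Lemma \ref{l.dio}, for almost every $\bc$ and all large $n$, they are defined for all $(s,E)$.

\begin{lemma}\label{l.comm}
There are $K_0,K_1>0$, independent of $M$ and of the family \eqref{e.brick}, such that for almost every $\bc$, all large $n$ and all $(s,E)$,
\begin{equation}\label{e.rho0}
\rho_0:=\max_a|f_a(0)|\ge\e^{-K_0n},
\end{equation}
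and, for every real $\rho$ with $\delta^{-1/4}\rho_0\le\rho\le\sigma$,
\begin{equation}\label{e.comm}
\max_{a,b}|I(f_af_b(\rho))-I(f_bf_a(\rho))|\ge\e^{-K_1n}.
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: a resonant perturbation.} Fix a cell, a radius $\rho\in[0,\sigma]$ and a letter $a\ge1$. Let $\chi_a\ge0$ be a fixed bump function in $U_a$ with $\chi_a(w_a)>0$. Let $\chi_1(z)$ be radial, supported in $|z|\le3\sigma/2$, and equal to $1$ near the disc $|z|\le\sigma$. Put
\[
Q_a=n^{-1}\chi_a(w)\chi_1(z)\im\big(\lambda\e^{\i nW(w)}z\big),
\]
where $\lambda\in\C$ and the real function $W$ are still to be chosen. In this step a dot denotes the derivative with respect to $R$, at $R=0$, in the direction $Q_a$.

By (U), $\dot G=0$ and $\dot g_{a'}=0$ for $a'\ne a$. Along solutions we have $I'=n\partial_\varphi R$. For $|z|\le\sigma$ the variation of $I(g_az)$ is therefore $\re(\Gamma(I)z)$, where
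\[
\Gamma(I)=\lambda\int\chi_a(w(\tau))\exp\Big(\i n\Big[W(w(\tau))-\int_0^\tau\partial_I\bar h\Big]\Big)\,\d\tau .
\]
The integrals are taken along the unperturbed orbit that defines $G_a$.

For $I=\rho^2/2$ this orbit crosses $U_a$ in one arc, which is a graph over the time coordinate of the flow box. Choose $W$, as a function of that coordinate, so that the bracket is constant on the arc. All derivatives of $W$ are then bounded uniformly in $n$. With a bounded $\lambda$ we can give $\Gamma(\rho^2/2)$ any prescribed value of modulus $1$.

Let $b\ne a$, and let $V(z)$ be the variation of $f_af_b(z)-f_bf_a(z)$. The terms containing $\dot\Phi$ cancel, because $\Phi[0]=\mathrm{id}$ and $S_aS_b=S_bS_a$. So $V$ is also the variation of $g_ag_b-g_bg_a$. Since $S_b$ preserves $I$, we get
\begin{equation}\label{e.var}
S_aS_b(z)\cdot V(z)=\re\big(\Gamma(I)(\e^{\i\alpha_b(I)}-1)z\big).
\end{equation}

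By \eqref{e.gap} we can choose $b$ so that $\varsigma:=|\e^{\i\alpha_b(\rho^2/2)}-1|\ge n^{-3}$. If $\rho>0$, we choose $\Gamma(\rho^2/2)$ so that
\[
S_aS_b(\rho)\cdot V(\rho)=\varsigma\rho .
\]
If $\rho=0$, we divide \eqref{e.var} by $|z|$ and let $z\to0$. This shows that we can choose $\Gamma(0)$ so that $\re V(0)=\varsigma$. In both cases the variation of $f_{a'}f_b-f_bf_{a'}$ vanishes for $a'\ne a$.

\emph{Step 2: analytic approximation.} Transport $Q_a$ to the original variables, by $\Psi$ and the scaling with $s$, and extend it by zero. The result has the form $\re(F\e^{\i n\widetilde W})$. Here $F$ is supported in a fixed compact set, $\widetilde W$ is real, and all derivatives of both are uniformly bounded.

By non-stationary phase there is a constant $C_*$ such that its Fourier transform is $\kO(|k|^{-j})$ on $|k|\ge C_*n$, for every $j$. Discarding these frequencies changes the function by $\kO(n^{-\infty})$ in every $C^r$ norm. It leaves a real entire function that is bounded by $\e^{Cn}$ on the polydisc of radius $2\varrho$. By Cauchy's estimate this function equals
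\[
\kappa\sum_\mu v^a_\mu\varrho^{-|\mu|}(w,z)^\mu,\qquad\text{with}\qquad\sum_\mu|v^a_\mu|\le\e^{K_*n}.
\]
The constant $K_*$ does not depend on $M$, $H_1$ or $\kappa$.

Put $\partial_a=\sum_\mu v^a_\mu\partial_{c_\mu}$. Then $\partial_aR=Q_a+\kO(n^{-\infty})$ in every $C^r$ norm. Moreover $Q_a$ is tame and $R$ is admissible. So for any quantity that is tame in $R$, its derivative $\partial_a$ at the actual parameter equals its variation from Step 1, up to $\kO(n^{-\infty})$.

\emph{Step 3: the centre.} For each $b$ fix five letters $a\in\{1,\dots,6\}\setminus\{b\}$. Let $\kC\in\R^5$ have the components $\re(f_af_b(0)-f_bf_a(0))$, regarded as functions of $\bc$ and $Y=(s,E)$. By tameness, $\kC$ satisfies the bounds required in Lemma \ref{l.sub}.

For the letter $b$ chosen in Step 1 with $\rho=0$, the matrix $(\partial_a\kC_{a'})$ equals $\varsigma(\mathrm{id}+o(1))$. Every point of the cell is therefore $(K_*+1)$-regular.

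Apply Lemma \ref{l.sub} and sum over the cells. Outside a set of $\bc$ of probability $\kO(\e^{-n})$ we obtain $|\kC|>\e^{-K'n}$ for all $(s,E)$ at which the $f_a$ are defined. Since $|\kC|\le n^B\rho_0$, this gives \eqref{e.rho0} with $K_0=K'+1$.

\emph{Step 4: the circles.} Now let $Y=(s,E,\rho)$, and let $\kC$ have the components $I(z_1)-I(z_2)$, where $z_1=f_af_b(\rho)$ and $z_2=f_bf_a(\rho)$. Consider a point at which \eqref{e.rho0} holds, $\rho\ge\delta^{-1/4}\rho_0$, and $b$ is as in Step 1. By \eqref{e.close},
\begin{equation}\label{e.rel}
|f_a(z)-S_a(z)|\le\rho_0+\delta|z| .
\end{equation}
Hence $z_1$ and $z_2$ both equal $S_aS_b(\rho)+\kO(n^B\delta^{1/4}\rho)$.

The derivative of $I(z_i)$ is $z_i\cdot\partial z_i$. Steps 1 and 2 therefore show that $(\partial_a\kC_{a'})=\varsigma\rho\,(\mathrm{id}+o(1))$. Since $\rho\ge\e^{-K_0n}$, the point is $(K_*+K_0+1)$-regular.

Apply Lemma \ref{l.sub} in every cell and for each of the seven values of $b$. This gives \eqref{e.comm} outside another set of probability $\kO(\e^{-n})$. The Borel--Cantelli lemma completes the proof.
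\end{proof}

\subsection{Drift of the action}\label{ss.drift}
Since $K_0$ and $K_1$ do not depend on $M$, we can now fix $M$ so that
\begin{equation}\label{e.M}
\delta^{M-1}\le\e^{-(2K_0+K_1)n}.
\end{equation}

\begin{lemma}\label{l.drift}
Assume \eqref{e.rho0} and \eqref{e.comm}. Let points $\tilde z(\ba)\in D$, indexed by all finite words, satisfy
\[
|\tilde z(\ba a)-f_a(\tilde z(\ba))|\le n^B2^{-L}.
\]
If $|\tilde z(\ba)|\le\sigma$, then there is a word $\ba'$ of length at most $\delta^{-1}$ such that
\[
I(\tilde z(\ba\ba'))\ge I(\tilde z(\ba))+\delta^M .
\]
\end{lemma}
\begin{proof}
Put $\rho=|\tilde z(\ba)|$. The errors $n^B2^{-L}$ are smaller than every power of $\delta$, and we absorb them in the estimates below.

\emph{Near the centre.} Let $\rho\le\delta^{-1/4}\rho_0$. Evaluating \eqref{e.mart} at $0$ gives $m(0)\ge\rho_0^2/14-\delta^M$. Since $m$ is radial, $\nabla m(0)=0$. On $|z|=\rho$ we thus have
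\[
m+q\ge\rho_0^2/14-\delta\rho^2-2\delta^M\ge\rho_0^2/20,
\]
by \eqref{e.rho0} and \eqref{e.M}. Some single letter therefore gives the required increase.

\emph{Away from the centre.} Let $\rho\ge\delta^{-1/4}\rho_0$. Use the coordinates $z=\rho\sqrt{1+2p}\,\e^{\i\varphi}$ with $|p|\le\frac14$, so that $I=\rho^2(\frac12+p)$. Put $\theta=\delta^{1/5}$. By \eqref{e.rel} and \eqref{e.close},
\[
f_a(p,\varphi)=\big(p+D_a(p,\varphi),\ \varphi+\alpha_a(I)+s_a(p,\varphi)\big),
\]
where $D_a$ and $s_a$ have $C^r$ norms at most $\theta$ for each fixed $r$. Let
\[
\eta=\max_{a,\varphi}|D_a(0,\varphi)|\le\theta .
\]
Two steps from the circle $p=0$ change $p$ by at most $3\eta$. So \eqref{e.comm} gives
\begin{equation}\label{e.eta}
6\rho^2\eta\ge\e^{-K_1n}.
\end{equation}

The circle $p=0$ and its image under $f_a$ enclose the same area. This means that $\int D_a(1+\partial_\varphi s_a)\,\d\varphi=0$ on $p=0$. Hence the mean of $D_a(0,\cdot)$ is at most $\theta\eta$ in modulus. By \eqref{e.mart}, $\sum_aD_a(0,\cdot)$ is constant up to $\kO(\delta^M/\rho^2)$, and this is $\kO(\theta\eta)$ by \eqref{e.M} and \eqref{e.eta}. We conclude that
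\begin{equation}\label{e.zero}
\sum_{a=0}^6D_a(0,\varphi)=\kO(\theta\eta)\qquad\text{for every }\varphi .
\end{equation}

Let $t_*=\lceil\theta^{-1/10}\rceil$, and let $a_1,\dots,a_{t_*}$ be independent, uniformly distributed letters. Denote the coordinates of $\tilde z(\ba a_1\dots a_t)$ by $(p_t,\varphi_t)$. Choose one more letter $a_{t_*+1}$ so as to maximise $D_a(0,\varphi_{t_*})$. By induction $|p_t|\le2t\eta$ for $t\le t_*+1$. It follows that
\begin{align}
p_{t+1}-p_t&=D_{a_{t+1}}(0,\varphi_t)+\kO(t_*\theta\eta),\label{e.p}\\
\varphi_{t_*}&=\varphi_0+\sum_{t=1}^{t_*}\alpha_{a_t}(\rho^2/2)+\kO(n^Bt_*^2\theta).\label{e.phi}
\end{align}
By \eqref{e.zero} and \eqref{e.p}, the expectation of $p_{t_*}$ is $\kO(\theta^{4/5}\eta)$.

Let $a_*$ be a letter at which the maximum $\eta$ is attained, and put $F=D_{a_*}(0,\cdot)^2/\eta^2$. Then $F\ge0$ and $\max F=1$. By \eqref{e.zero}, $\max_aD_a(0,\varphi)\ge\frac16\eta F(\varphi)-\kO(\theta\eta)$. Hence
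\begin{equation}\label{e.exp}
\mathbb E\,p_{t_*+1}\ge\tfrac16\eta\,\mathbb E\,F(\varphi_{t_*})-\kO(\theta^{4/5}\eta).
\end{equation}

Interpolation on the circle gives $\|D_{a_*}(0,\cdot)\|_{C^6}\le C_r\eta^{1-6/r}$ for every $r>6$. By \eqref{e.eta}, $\eta$ exceeds a fixed power of $\theta$. A large fixed $r$ therefore gives $\|F\|_{C^6}\le\theta^{-1/30}$. In particular the mean $\hat F_0$ of $F$ is at least $C^{-1}\theta^{1/30}$.

By \eqref{e.phi}, with $\lambda_k$ evaluated at $\rho^2/2$,
\[
\mathbb E\,F(\varphi_{t_*})=\sum_{k\in\Z}\hat F_k\lambda_k^{t_*}\e^{\i k\varphi_0}+\kO(\theta^{1/2}).
\]
For $k\ne0$, \eqref{e.gap} gives $|\lambda_k|^{t_*}\le C(nk)^4/t_*$, while $|\hat F_k|\le\theta^{-1/30}k^{-6}$. These terms contribute $\kO(n^4\theta^{1/15})$, which is negligible compared with $\hat F_0$.

Thus \eqref{e.exp} gives $\mathbb E\,p_{t_*+1}\ge\theta\eta$. Some word of length $t_*+1$ therefore increases $I$ by at least $\rho^2\theta\eta$. By \eqref{e.eta} and \eqref{e.M} this is at least $\delta^M$.
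\end{proof}

\subsection{Proof of Theorem \ref{t.main}}\label{ss.end}
The radius $\sigma$ is now fixed. In a fixed neighbourhood of $z=0$, the distance $|\psi_w(z)-\psi_w(0)|$ is uniformly comparable to $|z|$. Also, $\psi_w(0)$ is $C^1$-small when $\kU$ is small. We choose $r_1\ll\sigma$, then $r_0\ll r_1$, and then decrease $\kU$. For large $n$ the following then holds in the normal form coordinates:
\begin{itemize}
\item points with $|z|\le r_0$ in the original variables satisfy $|z|<\sigma/4$;
\item their action is smaller, by a fixed amount, than that of points with $|z|=r_1$ in the original variables;
\item points with $|z|=\sigma/2$ satisfy $|z|>r_1$ in the original variables.
\end{itemize}
By Lemma \ref{l.nf} and Cauchy's estimate, $|I'|\le Cn\e^{-c_0n}$ in these coordinates. This proves (a).

For (b), fix a family \eqref{e.brick} in $\kU$, and a $\bc$ for which the conclusions of Lemmas \ref{l.dio} and \ref{l.comm} hold. Let $\epsilon$ be small, let $|E|\le E_0$, and define $n$ and $s$ as in \eqref{e.slow}. Take $\Psi$, $\bar h$ and $R$ from a cell containing $(\bc,s,E)$.

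In the coordinates given by $\Psi$, the graph of $\zeta$ is again a $C^1$-small graph near the section. Intersect it with the zero energy level and with $\{\vartheta=0,\ \xi^s=0\}$. Along the graph, the derivative of the Hamiltonian with respect to $e$ is close to $1$. So, for small $r_0$ and $\kU$, the intersection contains a disc $\Delta$ as in Lemma \ref{l.tree}.

By that lemma, the points $\tilde z(\ba)=\Phi(z(\ba))$ satisfy the hypothesis of Lemma \ref{l.drift}. Start with the empty word and apply Lemma \ref{l.drift} repeatedly. We obtain a word $\ba$ of length at most $\delta^{-M-1}$ with $|\tilde z(\ba)|>\sigma$.

The maps $\Phi$ and $G_{\rm mid}$ change $|z|$ by at most $\delta$. The chain of $\ba$ therefore lies on an orbit of $\bar h+R$ that starts on $\Delta$ and reaches $|z|=\sigma/2$. Its slow component stays in a fixed compact subset of $\kV$. Until it first reaches $|z|=\sigma/2$ we have $\chi_0=1$, so by \eqref{e.R} it is an orbit of $H_\bc^{s,E}\circ\Psi$.

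In the original variables this is a solution of \eqref{e.sys} with energy $E$ that starts on the graph of $\zeta$, keeps $w\in\kV$, and reaches $|z|=r_1$. Each letter of $\ba$ takes slow time $\kO(L)$. Hence
\[
T\le Cn^3\delta^{-M-1}\le\e^{C_2/\epsilon},\qquad C_2=(M+1)c_0 . \qed
\]

\subsection{Remarks on the proof}

\begin{remark}\rm
The lower bounds of Lemma \ref{l.comm} are never compared with the error $\delta$ of the normal form. The gain in Lemma \ref{l.drift} is measured against the true size $\eta$ of the increments on the current circle, which remains unknown. The key estimate \eqref{e.zero} is relative to this size.
\end{remark}

\begin{remark}\rm
The theorem determines $\log T_\epsilon$ only up to a constant factor, and it gives no lower bound for the measure of the escaping orbits. The restriction to one fast degree of freedom is used in Lemma \ref{l.nf} and in the area argument leading to \eqref{e.zero}. With several fast frequencies our result applies only through invariant subsystems, as in Section \ref{ss.ex}.
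\end{remark}

\appendix
\section{The normal form and its dependence on the Hamiltonian}\label{a.nf}

We prove Lemma \ref{l.nf} along the lines of \cite{GL1,Nei}. Each operation below is analytic in $H$, and the number of operations depends only on $n$. In the fast variables we use the rotation invariant complex domains on which $|x+\i y|$ and $|x-\i y|$ are smaller than a given radius. If $\langle F\rangle=0$, then $\partial_\varphi\chi=F$ is solved on such a domain by
\[
\chi=\frac1{2\pi}\int_0^{2\pi}\varphi\,F\circ\mathrm{Rot}_\varphi\,\d\varphi,\qquad\|\chi\|\le\pi\|F\| .
\]

\emph{The frozen system.} Let $z_H(w)$ be the critical point of $H(w,\cdot)$ near $0$. By Taylor's formula,
\[
H=H(w,z_H)+\tfrac12\tilde A(w,z)(z-z_H)\cdot(z-z_H),
\]
where $\tilde A$ is symmetric and close to $A$. In the coordinate $\tilde A^{1/2}(z-z_H)$ the Hamiltonian is radial, and the area form has a positive density $a$.

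Put $a_t=\langle a\rangle+t(a-\langle a\rangle)$ and solve $\partial_\varphi b=a-\langle a\rangle$. The flow of $-(b/a_t)\partial_\varphi$ preserves circles, and at time one it pulls the density $a$ back to $\langle a\rangle$. The radial change of variables $I\mapsto\int_0^I\langle a\rangle$ then makes the density equal to $1$. This defines $\psi_w$ and $h_H$. For $H=H_*$ we have $\partial_Ih_H(w,0)=\sqrt{\det A(w)}>0$.

\emph{The symplectic form.} Let $\Psi_0(w,z)=(w,\psi_w(z))$. The form $\Psi_0^*(x\,\d y)-x\,\d y$ is closed on each fibre $w=\mathrm{const}$. Up to an exact form it therefore equals a one-form $\beta$ with only $\d w$ components, and $\Psi_0^*\Omega_n=\Omega_n+n^{-1}\d\beta$.

Following Moser's method, define $Y_t$ by
\[
\iota_{Y_t}(\Omega_n+tn^{-1}\d\beta)=-n^{-1}\beta .
\]
The $\d z$ components of this equation give $Y_t^z=\kO(|Y_t^w|)$. The $\d w$ components then give $Y_t=\kO(1/n)$. Composing $\Psi_0$ with the time-one map of $Y_t$ yields a map that preserves $\Omega_n$ and transforms $H$ into $h_H+\kO(1/n)$.

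\emph{Averaging.} Use the bracket $\{\,,\}=\{\,,\}_z+n^{-1}\{\,,\}_w$. Given a Hamiltonian $h_j(w,I)+F_j$, solve $\{h_j,\chi_j\}_z=\langle F_j\rangle-F_j$. We have $\|\chi_j\|\le C\|F_j\|$ as long as $\partial_Ih_j$ is bounded away from zero.

The time-one map $\phi^1$ of $\chi_j$ transforms the Hamiltonian into $h_{j+1}+F_{j+1}$, where $h_{j+1}=h_j+\langle F_j\rangle$ and
\[
F_{j+1}=n^{-1}\{h_j,\chi_j\}_w+\int_0^1\big\{(1-t)\{h_j,\chi_j\}+F_j,\ \chi_j\big\}\circ\phi^t\,\d t .
\]
Shrink the domain by $\varepsilon_j\ge1/n$. Suppose that $\|F_j\|\ll\varepsilon_j^2$ and that $\partial_wh_j$ is bounded. Then Cauchy's estimate gives
\[
\|F_{j+1}\|\le C\Big(\frac1{n\varepsilon_j}+\frac{\|F_j\|}{\varepsilon_j^2}\Big)\|F_j\| .
\]

Two steps with a fixed small $\varepsilon_j$ reduce the remainder to $\kO(n^{-3})$. After that we take $\varepsilon_j=4C/n$, so that each step halves the remainder. The total displacement, and the total change of $h_j$ and of its first derivatives, are $\kO(\sum_j\|F_j\|/\varepsilon_j)=\kO(1/n)$. The assumptions above therefore persist. We can perform $\lfloor cn\rfloor$ steps, with a small fixed $c>0$, while losing only a fixed fraction of the domain. This proves Lemma \ref{l.nf}. \qed

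\end{document}
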